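\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Gram{\mathbb G}
\def\Gr{\mathcal G}
\def\D{\mathcal D}
\def\HH{\mathscr H}
\def\B{\mathcal B}
\def\n{\mathbf n}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\la{\lambda}

\begin{document}

\title[KdV solitons on an arbitrary bounded background]{Solitons of the Korteweg--de Vries equation on an arbitrary bounded background: velocities, scattering and the kinetic equation}
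\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bertola, Jenkins and Tovbis described the velocities and the scattering of $N$ solitons of the Korteweg--de Vries (KdV) equation on a cnoidal wave. We replace the cnoidal wave by any smooth bounded solution. On every such background the solitons separate linearly in time, in the order of their eigenvalues, with an exponentially small remainder. If the initial profile of the background has a density of states, then the solitons have asymptotic velocities and their mean shifts are sums of pair shifts. Both are determined by the density of states alone. The same method gives the hydrodynamic limit of every uniformly bounded family of solutions whose initial local densities of states converge. In particular we prove El's kinetic equation and equation of state for KdV soliton gases of any density, on a finite gap background of any genus. The proofs rest on the subharmonicity of the growth rate of the transfer matrix in every direction of space-time.
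\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

The Korteweg--de Vries equation
\begin{equation}\label{kdv}
u_t+u_{xxx}+6uu_x=0
\end{equation}
has the solitons $2\kappa^2\cosh^{-2}\kappa(x-4\kappa^2t-x_0)$, and the Kay--Moses determinant \cite{KM} superposes $N$ of them. For large $|t|$ the solitons separate, and their velocities are ordered by their eigenvalues $-\kappa_j^2$. The total displacement of the $j$th soliton is a sum of the pair shifts $\pm\kappa_j^{-1}\ln|(\kappa_j+\kappa_k)/(\kappa_j-\kappa_k)|$.

Solitons on a cnoidal wave go back to \cite{KuM}. Bertola, Jenkins and Tovbis \cite[Theorem 1.1]{BJT} obtained for them a determinant formula, the ordered velocities and the averaged shifts, by degenerating Theta functions. They also derived, formally, the nonlinear dispersion relations (NDR) and the equation of state of a soliton gas on that background. Finite gap backgrounds of any genus are understood as well. Gesztesy and Svirsky \cite{GS} constructed solitons on them. Mikikits-Leitner and Teschl \cite{MLT} found the long-time asymptotics of their decaying perturbations, including the monotonicity of the velocity and the phase shifts. See \cite{Kod} for a recent treatment by degeneration, and \cite{GGJMM} for a soliton crossing a particular condensate of the modified KdV equation. All these results rely on an algebraic curve. A general background, such as a soliton gas, has no such curve, and its spectrum may be partly singular.

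In a gas the velocity is predicted by the kinetic theory of Zakharov \cite{Zak} and El \cite{El}, an instance of generalized hydrodynamics \cite{BDE}. To our knowledge this theory has not been derived from \eqref{kdv}. Doyon \cite{Doy} recently located the solitons in a KdV gas under density assumptions, and left the kinetic equation for future work. For the Toda lattice, Aggarwal \cite{Agg} proved the velocity formula at thermal equilibrium. Aggarwal and Nicoletti \cite{AN} proved the hydrodynamic limit for independent random data of small positive density. Both proofs use the localization of eigenvectors.

In this paper we extend the theorem of \cite{BJT} to all bounded backgrounds, and we derive the kinetic equation. We assume no randomness, localization or smallness of the density.

A \emph{background} is a real solution $u\in C^\infty(\R^2)$ of \eqref{kdv} with $\sup_{\R^2}|u|<\infty$. Examples are the finite gap solutions, all smooth periodic solutions, and the limits of multi-soliton solutions with bounded eigenvalues. Equation \eqref{kdv} is the compatibility condition of
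\begin{equation}\label{lax}
L\psi:=-\psi_{xx}-u\psi=\la\psi,\qquad \psi_t=(4\la-2u)\psi_x+u_x\psi .
\end{equation}
The spectrum $\Sigma$ of $L$ in $L^2(\R)$ does not depend on $t$. For $\la\notin\Sigma$ the system \eqref{lax} has a nonzero solution that is square integrable at $x=+\infty$. It is unique up to a constant factor and is called the \emph{Weyl solution}. We write $\langle\psi,\chi\rangle(x,t)=\int_x^\infty\psi\chi\,dy$.

Fix real numbers $\la_1<\dots<\la_N$ outside $\Sigma$, and real Weyl solutions $\psi_1,\dots,\psi_N$ at these points. Their normalizations play the role of norming constants. Put
\begin{equation}\label{defs}
\Gram=[\langle\psi_j,\psi_k\rangle]_{j,k=1}^N,\qquad
\tau_S=\det[\Gram_{jk}]_{j,k\in S},\qquad
I_j^\pm=\frac{\tau_{S_j^\pm\cup\{j\}}}{\tau_{S_j^\pm}},
\end{equation}
where $\tau_\emptyset=1$, $S_j^+=\{k:k<j\}$ and $S_j^-=\{k:k>j\}$. We shall see that $I_j^\pm$ decreases strictly in $x$ from $\infty$ to $0$. As in \cite[Section 4]{BJT}, the outgoing and incoming \emph{positions} $x_j^\pm(t)$ are defined by $I_j^\pm=1$. The \emph{shift} is $D_j(t;u,\psi_j)=x_j^+(t)-x_j^-(t)$. It does not depend on the normalization of the other $\psi_k$.

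The shift oscillates even on a cnoidal wave, so it has to be averaged. A general background has no period, and we average over repeated collisions instead. A soliton with eigenvalue $\mu$ and real Weyl solution $\phi$ has $u$ on its right. On its left the pair $(u,\psi_j)$ is replaced by
\begin{equation}\label{belt}
\B_\mu(u,\psi_j)=\Big(u+2\pa_x^2\ln\langle\phi,\phi\rangle,\ \ \psi_j-\frac{\langle\psi_j,\phi\rangle}{\langle\phi,\phi\rangle}\phi\Big).
\end{equation}
These maps commute and preserve $\Sigma$. The \emph{mean shift} is
\begin{equation}\label{mean}
\overline D_j=\lim_{n\to\infty}\frac1{n^{N-1}}\sum_{0\le n_k<n\ (k\ne j)}D_j\Big(t;\prod_{k\ne j}\B_{\la_k}^{n_k}(u,\psi_j)\Big).
\end{equation}
On a cnoidal wave this is the average over a period, see Remark \ref{cnoidal}.

Let $\mathcal N_t[a,b]$ be the counting measure of the Dirichlet eigenvalues of $L$ on $[a,b]$ at time $t$. We say that $u$ has the \emph{density of states} $\rho$ if $\ell^{-1}\mathcal N_0[0,\ell]$ and $\ell^{-1}\mathcal N_0[-\ell,0]$ both converge vaguely to $\rho$ as $\ell\to\infty$. This is a condition on $u(\cdot,0)$ only. It holds for almost periodic profiles and for almost every realization of an ergodic one.

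Let $\D(O)$ be the space of real functions on an open set $O\subset\C$ that are locally differences of two bounded subharmonic functions. The Laplacian $\Delta f$ of such a function is a measure. Put $\kappa=\sqrt{-\la}$ with $\Re\kappa\ge0$, and $\mathcal S=\{|\arg(-\la)|\le3\pi/4\}$. We write $f\simeq f_0$ if, as $\la\to\infty$, the difference $f-f_0$ is $O(|\la|^{3/2})$ in $\C$ and tends to $0$ in $\mathcal S$. The quasi-momentum and the quasi-energy are replaced by the solutions $\gamma,\omega\in\D(\C)$ of the NDR
\begin{equation}\label{ndr}
\Delta\gamma=2\pi\rho,\quad \gamma\simeq\Re\kappa;\qquad\qquad
\gamma\,\Delta\omega=\omega\,\Delta\gamma,\quad \omega\simeq4\Re\kappa^3 .
\end{equation}
The first equation is the Thouless formula, and $\gamma$ is the Lyapunov exponent. For $\mu\in\R\setminus\Sigma$, the interaction kernel $\Gr=\Gr(\cdot,\mu)\in\D(\C\setminus\{\mu\})$ is the solution of
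\begin{equation}\label{green}
\gamma\,\Delta\Gr=\Gr\,\Delta\gamma,\qquad \Gr+\ln|\la-\mu|\ \text{ harmonic near }\mu,\qquad \Gr\ \text{ bounded near }\infty .
\end{equation}

Section \ref{sec:gen} studies the large scale limits $H(X,T;\la)$ of $-\ln|\psi|$, where $\psi$ is the Weyl solution. The main observation is that $|H(P;\la)-H(P';\la)|$ is subharmonic in $\la$ for any two space-time points $P,P'$, and that this property determines $H$ from its initial values. Section \ref{sec:vel} treats the velocities, Section \ref{sec:scat} the scattering, and Section \ref{sec:gas} the gas. The potential theory is collected in Appendix \ref{app}.

Several ingredients come from earlier work. The subharmonicity of the spatial Lyapunov exponent is classical \cite{CS}. Our compactness arguments follow those for root asymptotics \cite{EL,ELY}. The function $H$ corresponds to the contracted coordinate of generalized hydrodynamics, and $\Delta H$ to its height field \cite{HD,AN}. Potential theory was applied to the zero dispersion limit in \cite{LL} and to the NDR in \cite{KT}.

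The results are as follows. Part [1] of the first theorem is the known double commutation formula \cite{MS,GS,GT,Ryb}, and is included to make the statement complete.

\begin{theorem}\label{main}
Let $u$ be any background.

\smallskip\noindent{\bf[1]} The function $u_N=u+2\pa_x^2\ln\det[\mathbf 1_N+\Gram]$ is a bounded solution of \eqref{kdv} with spectrum $\Sigma\cup\{\la_1,\dots,\la_N\}$.

\smallskip\noindent{\bf[2]} There is $\delta>0$ such that, uniformly in $x\in\R$,
\begin{equation}\label{resolution}
u_N=u+\sum_{j=1}^N2\pa_x^2\ln(1+I_j^\pm)+O(e^{-\delta|t|}),\qquad t\to\pm\infty .
\end{equation}
The $j$th term is a single soliton with eigenvalue $\la_j$ on the background $u+2\pa_x^2\ln\tau_{S_j^\pm}$, whose spectrum is $\Sigma$. The shifts $D_j$ are bounded in $t$, and $(x_j^\pm(t)-x_{j+1}^\pm(t))/t\ge\delta$ for large $|t|$.

\smallskip\noindent{\bf[3]} Suppose that $u$ has a density of states $\rho$. Then \eqref{ndr} has a unique solution, $\gamma>0$ off $\Sigma$, and
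\[
x_j^\pm(t)=V(\la_j)\,t+o(|t|),\qquad V=\omega/\gamma .
\]
The function $V$ is strictly decreasing on the whole set $\R\setminus\Sigma$. In particular there is $\la_*\in(-\infty,\infty]$ such that the solitons with $\la_j<\la_*$ move to the right and those with $\la_j>\la_*$ move to the left.

\smallskip\noindent{\bf[4]} Under the same hypothesis \eqref{green} has a unique solution, which is positive off $\Sigma$. The limit \eqref{mean} exists locally uniformly in $t$, and
\begin{equation}\label{shift}
\overline D_j=\frac1{\gamma(\la_j)}\sum_{k>j}\Gr(\la_j,\la_k)-\frac1{\gamma(\la_j)}\sum_{k<j}\Gr(\la_j,\la_k).
\end{equation}
\end{theorem}

For the second theorem, let $\Sigma_0$ be the spectrum of a finite gap solution of any genus $g\ge0$. Let $\gamma_0,\omega_0$ solve \eqref{ndr} for that solution, and let $\Gr_0$ be the Green function of $\C\setminus\Sigma_0$. A background is \emph{reflectionless on $\Sigma_0$} if, for all $(x,t)$, the diagonal of the kernel of $(L-\la)^{-1}$ has purely imaginary boundary values almost everywhere on $\Sigma_0$.

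\begin{theorem}\label{gas}
Let $u^\eps$, $\eps\to0$, be uniformly bounded backgrounds. Suppose that $\eps\,\mathcal N^\eps_0[a/\eps,b/\eps]$ converges vaguely for all $a<b$.

\smallskip\noindent{\bf[1]} There are measures $\rho_{X,T}$ such that, for all $T\in\R$ and $a<b$,
\[
\eps\,\mathcal N^\eps_{T/\eps}[a/\eps,b/\eps]\longrightarrow\int_a^b\rho_{X,T}\,dX\qquad\text{vaguely.}
\]
These limits are determined by the limits at $T=0$. For almost every $(X,T)$ the NDR \eqref{ndr} with $\rho=\rho_{X,T}$ have a unique solution, and $\Delta\omega=2\pi v\rho$ with $v$ locally bounded. In the sense of distributions,
\begin{equation}\label{kinetic}
\pa_T\rho+\pa_X(v\rho)=0 .
\end{equation}

\noindent{\bf[2]} If the $u^\eps$ are reflectionless on $\Sigma_0$, then for almost every $(X,T)$ and $\rho_{X,T}$-almost every $\la\notin\Sigma_0$,
\begin{equation}\label{eos}
v(\la)=\frac{\omega_0(\la)}{\gamma_0(\la)}+\frac1{\gamma_0(\la)}\int_{\R\setminus\Sigma_0}\Gr_0(\la,\mu)\,[v(\la)-v(\mu)]\,d\rho(\mu).
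\end{equation}
\end{theorem}

The convergence assumed in Theorem \ref{gas} always holds along a subsequence. Part [2] covers finite gap solutions of growing genus whose spectra contain $\Sigma_0$ and lie in a fixed half-line, and also their multi-soliton degenerations, with arbitrary phases. For these the uniform bound follows from the trace formula. For $\Sigma_0=[0,\infty)$ and $\la<0$ we have $\gamma_0=\kappa$, $\omega_0=4\kappa^3$ and $\Gr_0(-\kappa^2,-\eta^2)=\ln|(\kappa+\eta)/(\kappa-\eta)|$, so that \eqref{kinetic}--\eqref{eos} is the system of \cite{El}. For $g=1$, \eqref{eos} is the equation of state derived formally in \cite[Section 5]{BJT}.

\begin{remark}\label{cnoidal}
Suppose that $\gamma=0$ on $\Sigma$, as is the case for finite gap and periodic backgrounds. Then $\gamma$ is a barrier at every point of $\Sigma$. Hence the Green function of $\C\setminus\Sigma$, extended by zero, solves \eqref{green}. For the stationary cnoidal wave, in the notation of \cite{BJT},
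\[
\la_j=\frac{b_j}4,\qquad\gamma(\la_j)=\frac{|P_j|}2,\qquad \Gr(\la_j,\la_k)=\ln\left|\frac{\theta_1(\beta_j-\beta_k^\star)}{\theta_1(\beta_j-\beta_k)}\right| .
\]
Here $\B_\mu$ translates the wave, and a change of normalization of $\psi_j$ amounts to a translation in $t$. So each term of \eqref{mean} is a time translate of the periodic function $D_j$, and $\overline D_j$ is its average over a period. Thus \eqref{shift} reduces to the formula of \cite[Theorem 1.1]{BJT}.
\end{remark}

\begin{remark}
Boundedness for all times is a hypothesis; we do not deduce it from the initial data. We obtain no rate of convergence in Theorem \ref{main}\,[3], [4] or in Theorem \ref{gas}. By contrast, the results of \cite{Agg,AN} for the Toda lattice allow unbounded data and give rates.
\end{remark}

\section{Generalities about bounded backgrounds and their scaling limits}\label{sec:gen}

Fix $K>0$ and a closed set $\Sigma\subset[-K,\infty)$. Let $\mathcal U$ be the class of backgrounds with $|u|\le K$ and spectrum contained in $\Sigma$. When we study a single background, $\Sigma$ is its spectrum. Put $\Lambda=(1+K+|\la|)^{1/2}$ and $p=(x,t)$.

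\subsection{Transfer matrices and Weyl solutions}
For a solution $\psi$ of \eqref{lax} let $\Psi=(\psi,\psi_x)^\intercal$. The transfer matrix is defined by $\Psi(p)=M_\la(p,p')\Psi(p')$. It is entire in $\la$ and has determinant $1$. A direct computation from \eqref{lax} gives
\begin{equation}\label{cons}
\pa_t|\psi|^2=\pa_xJ,\qquad J=(8\Re\la+2u)|\psi|^2+4|\psi_x|^2 .
\end{equation}
We use the weight $w(y)=(1+e^{-4\Lambda y})^{-1}$, which satisfies $0<w'\le4\Lambda w$ and $|w''|\le4\Lambda w'$. We also use Shnol's theorem \cite{Sim}: for a bounded potential, the spectrum is the closure of the set of real $\la$ for which $L\psi=\la\psi$ has a nonzero polynomially bounded solution.

\begin{lemma}\label{transfer}
We have $0\le\ln\|M_\la(p,p')\|\le C\Lambda^3(1+|p-p'|)$ with an absolute constant $C$. The spectrum of $L$ does not depend on $t$. A solution of \eqref{lax} that is square integrable at $+\infty$ (or $-\infty$) at one time is so at all times.
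\end{lemma}

\begin{proof}
The function $e=\Lambda^2|\psi|^2+|\psi_x|^2$ satisfies $|e_x|\le2\Lambda e$. This gives the bound in the $x$ direction. It also justifies the integrations by parts below, since $w'$ decays like $e^{-4\Lambda|y|}$. Let
\[
\mathcal E(x,t)=\int_\R w'(y-x)|\psi(y,t)|^2dy .
\]
Integrating by parts,
\[
\int w'|\psi_x|^2\le4\Lambda\int w'|\psi||\psi_x|+\Lambda^2\mathcal E\le\frac12\int w'|\psi_x|^2+9\Lambda^2\mathcal E .
\]
Hence $\int w'|\psi_x|^2\le18\Lambda^2\mathcal E$. So $\Lambda^2\mathcal E$ is comparable to $\int w'e$, and therefore to $e(x,t)$, with absolute constants. Moreover
\begin{equation}\label{flux}
\int w'|J|\le80\Lambda^2\mathcal E .
\end{equation}
By \eqref{cons}, $|\mathcal E_t|=|\int w''J|\le320\Lambda^3\mathcal E$, which gives the bound in the $t$ direction. In particular $M_\la((x,t),(x,0))$ and its inverse are bounded in $x$. The last two claims follow from this and Shnol's theorem.
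\end{proof}

For $\la\notin\Sigma$ let $\psi^\pm$ be nonzero solutions of \eqref{lax} that are square integrable at $\pm\infty$. Locally they can be chosen holomorphic in $\la$. Their Wronskian $W=\det(\Psi^+,\Psi^-)$ is a nonzero constant. Define
\[
F(x,t)=\int_\R w(y-x)|\psi^+(y,t)|^2dy,\qquad h(p;\la)=-\frac12\ln\frac{F(p)}{F(0)} .
\]

Call a pair of nonzero vectors $v^\pm\in\C^2$ \emph{transversal} if $|v^+||v^-|\le C|\det(v^+,v^-)|$. If $A\in SL_2(\C)$ maps a transversal pair to a transversal pair, then
\begin{equation}\label{trans}
\ln\|A\|=\big|\ln(|Av^+|/|v^+|)\big|+O(1),
\end{equation}
with an error that depends only on $C$. Indeed, $\|A\|$ is comparable to the larger of the ratios $|Av^\pm|/|v^\pm|$, and their product is comparable to $1$.

\begin{lemma}\label{weyl}
The following hold with constants independent of $u\in\mathcal U$ and of the space-time points, and locally uniform in $\la\in\C\setminus\Sigma$.
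\begin{enumerate}
\item[(a)] The pair $\Psi^\pm(p)$ is transversal, and $|\Psi^+(y,t)|\le Ce^{-c(y-x)}|\Psi^+(x,t)|$ for $y\ge x$, with $c>0$. Also $F\asymp|\Psi^+|^2\asymp\int_x^\infty|\psi^+|^2$. For nonreal $\la$ we have $|\psi^\pm|\asymp|\Psi^\pm|$, with constants that depend also on $\Im\la$.
\item[(b)] $0<h_x\le2\Lambda$ and $|h_t|\le80\Lambda^2h_x$.
\item[(c)] $\ln\|M_\la(p,p')\|=|h(p)-h(p')|+O(1)$.
\item[(d)] Each $\la_0\notin\Sigma$ is the centre of a disc, independent of $u$ and $p$, on which $h(p;\cdot)$ differs from a harmonic function by $O(1)$.
\item[(e)] For large $\la\in\mathcal S$ we have $|h-\Re(\kappa x-4\kappa^3t)|\le C_K(|x|+|t|)/|\kappa|+O(1)$, where $C_K$ depends only on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Combes--Thomas estimate \cite{GK} states that for $y\ge x$
\[
\|\mathbf 1_{[x-1,x]}(L-\la)^{-1}\mathbf 1_{[y,y+1]}\|\le Ce^{-c(y-x)},
\]
with constants controlled by $K$, $|\la|$ and the distance from $\la$ to the spectrum. This operator has the rank one kernel $\psi^-(x')\psi^+(y')/W$. The $L^2$ norm of a solution on a unit interval is comparable to $|\Psi|$ at an endpoint. So $|\Psi^-(x)||\Psi^+(y)|\le C|W|e^{-c(y-x)}$. Together with $|W|\le|\Psi^-(x)||\Psi^+(x)|$, this gives the first two claims. The comparisons for $F$ follow, using $|e_x|\le2\Lambda e$ to the left of $x$. The last claim follows from
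\begin{equation}\label{form}
\Im(\overline{\psi^\pm}\,\psi^\pm_x)=\Im\la\int_x^{\pm\infty}|\psi^\pm|^2dy .
\end{equation}

(b) We have $F_x=-\mathcal E$, $0<\mathcal E\le4\Lambda F$ and $F_t=-\int w'J$. Now use \eqref{flux}.

(c) This follows from (a) and \eqref{trans}.

(d) The projection $\Pi(p;\la)$ onto $\Psi^+(p)$ along $\Psi^-(p)$ is holomorphic in $\la$, and bounded by (a). Let $v_p$ be a unit vector in its range at $\la_0$. By Cauchy's estimate, $|\Pi v_p-v_p|\le\frac12$ on a fixed disc about $\la_0$. On that disc $|v_p^*\Psi^+(p)|\ge\frac13|\Psi^+(p)|$. So $h=-\ln|v_p^*\Psi^+(p)/v_0^*\Psi^+(0)|+O(1)$ there.

(e) If $(\Re\kappa)^2>K$, the map $r\mapsto\int_x^\infty e^{-2\kappa(y-x)}(u+r^2)\,dy$ is a contraction of the ball $\|r\|_\infty\le K/\Re\kappa$. Its fixed point satisfies $r_x=2\kappa r-u-r^2$, so $\psi^+_x/\psi^+=-\kappa+r$. By \eqref{lax},
\[
\psi^+_t/\psi^+=4\kappa^3-2\kappa r^2-2ur+(u-2\kappa r)_x .
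\]
Let $f=\ln|\psi^+|+\Re(\kappa x-4\kappa^3t)$. In $\mathcal S$ we have $\Re\kappa\asymp|\kappa|$. Hence $f_x=O(1/|\kappa|)$, and $f_t$ is $O(1/|\kappa|)$ plus the $x$-derivative of a bounded function. So the average of $f(y,t)-f(y,0)$ over $y\in[0,|t|]$ is $O(|t|/|\kappa|)+O(1)$. With the bound on $f_x$ this proves (e).
\end{proof}

\subsection{Scaling limits}
Write $P=(X,T)$. Let $\HH$ be the set of all limits, locally uniform on $\R^2\times(\C\setminus\Sigma)$, of sequences
\begin{equation}\label{scaled}
H_n(P;\la)=\eps_nh_{u_n}(P/\eps_n;\la),\qquad u_n\in\mathcal U,\quad\eps_n\to0^+ .
\end{equation}
By Lemma \ref{weyl}(b),(d), every such sequence has a convergent subsequence. The limits are uniformly Lipschitz in $P$, harmonic in $\la$, and zero at $P=0$. A diagonal argument shows that $\HH$ is closed, hence compact. Translating $u_n$ and rescaling $\eps_n$, we see that $\HH$ is invariant under
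\begin{equation}\label{blow}
H\longmapsto\delta^{-1}\big(H(P_0+\delta\,\cdot\,)-H(P_0)\big),\qquad P_0\in\R^2,\ \delta>0 .
\end{equation}

\begin{proposition}\label{limits}
Every $H\in\HH$ extends to all $\la\in\C$ by taking vertical limits, and has the following properties.
\begin{enumerate}
\item[(H1)] $H(P)\in\D(\C)$ is harmonic off $\Sigma$ and invariant under $\la\mapsto\bar\la$, and $H(X,T)\simeq\Re(\kappa X-4\kappa^3T)$.
\item[(H2)] For each $\la\in\C$, $H$ is Lipschitz in $P$ with constant $C\Lambda^3$. If $X-X'\ge80\Lambda^2|T-T'|$, then $H(X,T)\ge H(X',T')$.
\item[(H3)] For all $P,P'$ the function $|H(P)-H(P')|$ is subharmonic in $\C$.
\item[(H4)] Let $H$ be the limit of \eqref{scaled}. Then for all $T$ and $a<b$ the counting measures of $u_n$ satisfy
\[
\eps_n\mathcal N_{T/\eps_n}[a/\eps_n,b/\eps_n]\to\tfrac1{2\pi}\Delta\big(H(b,T)-H(a,T)\big)\quad\text{vaguely.}
\]
\end{enumerate}
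\end{proposition}

\begin{proof}
For $\la\notin\Sigma$, (H2) follows from Lemma \ref{weyl}(b). The functions $\eps_n\ln\|M_\la(P/\eps_n,P'/\eps_n)\|$ are subharmonic in $\C$. They are locally uniformly bounded by Lemma \ref{transfer}, and they converge off $\Sigma$ to $|H(P)-H(P')|$ by Lemma \ref{weyl}(c). So this limit extends to a locally bounded subharmonic function $d_{P,P'}$ on $\C$.

Given $P$ and a disc in $\C$, choose $P''$ so far to the left that $H(P)\ge H(P'')$ and $H(0)\ge H(P'')$ in the disc. There $H(P)=d_{P,P''}-d_{0,P''}$ off $\Sigma$, and both terms are harmonic off $\R$. By the Riesz decomposition and monotone convergence, a subharmonic function whose Laplacian is carried by $\R$ is continuous along vertical lines. So the vertical limits of $H(P)$ exist and define an element of $\D(\C)$, and (H2) extends to all $\la$.

The functions $|H(P)-H(P')|$ and $d_{P,P'}$ lie in $\D(\C)$ and agree almost everywhere, hence everywhere. This is (H3). The symmetry in (H1) holds for $h$, and the asymptotics follow from (H2) and Lemma \ref{weyl}(e).

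For (H4) let $p=(b,T)/\eps_n$ and $p'=(a,T)/\eps_n$. The Dirichlet eigenvalues are the zeros, all simple, of the entry
\[
m_{12}(\la)=\big(\psi^+(p')\psi^-(p)-\psi^-(p')\psi^+(p)\big)/W
\]
of $M_\la(p,p')$. For nonreal $\la$, Lemma \ref{weyl}(a) shows that the two terms are comparable in modulus to $e^{\pm(h(p)-h(p'))}$, and that $h(p)-h(p')\to\infty$. So $\eps_n\ln|m_{12}|\to H(b,T)-H(a,T)$ off $\R$. These subharmonic functions are locally uniformly bounded above. By (P1) of Appendix \ref{app} they converge in $L^1_{\rm loc}(\C)$, and so their Laplacians converge.
\end{proof}

The next theorem is the key step. Property (H3) acts in it as Kruzhkov's entropy inequalities \cite{Kru} do for a scalar conservation law.

\begin{theorem}\label{unique}
An element $H\in\HH$ is determined by the measures $\Delta H(X,0)$, $X\in\R$.
\end{theorem}

\begin{proof}
Let $H_1,H_2$ have the same measures. By (H1) and Lemma \ref{liouville}(a), $H_1(Y,0)=H_2(Y,0)=:g_Y$ for all $Y$. Fix $P$ and let $f_i=H_i(P)$. By (H3) and Lemma \ref{kato},
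\begin{equation}\label{entropy}
(f_i-g_Y)\,\Delta(f_i-g_Y)\ge0,\qquad Y\in\R,\quad i=1,2 .
\end{equation}
By (H2), for each $\la\in\C$ the numbers $f_1(\la),f_2(\la)$ lie in the range of the continuous function $Y\mapsto g_Y(\la)$. Hence
\[
\{f_1>f_2\}=\bigcup_{Y\in\mathbb Q}\{f_1>g_Y>f_2\}.
\]
On each set of this union \eqref{entropy} gives $\Delta f_1\ge\Delta g_Y\ge\Delta f_2$. The same holds with the indices exchanged. So $(f_1-f_2)\Delta(f_1-f_2)\ge0$. Since $f_1-f_2\simeq0$, Lemma \ref{liouville}(a) gives $f_1=f_2$.
\end{proof}

\section{Velocity of a single soliton on a bounded background}\label{sec:vel}

\subsection{Homogeneous states}
Call $(\gamma,\omega)$ a \emph{homogeneous state} if $X\gamma(\la)-T\omega(\la)$ belongs to $\HH$. These states form a compact set.

\begin{proposition}\label{homog}
Let $H\in\HH$ satisfy $H(X,0)=X\gamma$ for all $X$. Then $H=X\gamma-T\omega$ for some $\omega$. The function $\gamma$ is nonnegative, subharmonic, and positive off $\Sigma$. The pair $(\gamma,\omega)$ is the unique solution of \eqref{ndr} with $\rho=\Delta\gamma/2\pi$. Moreover $\Delta\omega=2\pi v\rho$ with $v$ locally bounded, and $\omega=v\gamma$ holds $\rho$-almost everywhere.
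\end{proposition}

\begin{proof}
By \eqref{blow}, $H(a+X,T)-a\gamma$ belongs to $\HH$, and it has the same initial values as $H$. Theorem \ref{unique} gives $H(X,T)=X\gamma+H(0,T)$. Then $H(X,b+T)-H(0,b)$ also has the same initial values. So $H(0,T)$ is additive in $T$, hence linear.

By (H2) and (H3), $\gamma$ is nonnegative and subharmonic. It is harmonic and not identically zero on the connected set $\C\setminus\Sigma$, so it is positive there. By (H3), $|\omega-c\gamma|=|H(c,1)|$ is subharmonic for every real $c$. Lemma \ref{key} gives $\gamma\Delta\omega=\omega\Delta\gamma$, and with (H1) this is \eqref{ndr}. Uniqueness follows from Lemmas \ref{key} and \ref{liouville}(a), applied to the difference of two solutions.

On the disc $|\la|<R$, with $c=80(1+K+R)$, the functions $c\gamma\pm\omega$ are nonnegative by (H2), hence subharmonic by (H3). So $\Delta\omega=v\Delta\gamma$ with $|v|\le c$ there. Then $\gamma\Delta\omega=\omega\Delta\gamma$ gives the last claim.
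\end{proof}

\begin{corollary}\label{lln}
If $u$ has the density of states $\rho$, then \eqref{ndr} has a unique solution, which is a homogeneous state. Locally uniformly in $\la\notin\Sigma$,
\[
h(x,t;\la)=\gamma(\la)x-\omega(\la)t+o(|x|+|t|).
\]
\end{corollary}

\begin{proof}
Let $H$ be a limit of \eqref{scaled} with $u_n=u$. By (H4), $\Delta H(X,0)=2\pi X\rho$ for all real $X$. By Lemma \ref{liouville}(a), $H(X,0)=XH(1,0)$. Proposition \ref{homog} applies, and shows that all limits coincide.
\end{proof}

\subsection{The order of the velocities}

\begin{theorem}\label{order}
For every homogeneous state, $V=\omega/\gamma$ is strictly decreasing on $\R\setminus\Sigma$, and $V(\la)\to+\infty$ as $\la\to-\infty$.
\end{theorem}

\begin{proof}
The limit follows from (H1). Fix $c\in\R$ and let $f=\omega-c\gamma$. By (H3) and Lemma \ref{kato}, both $f^\pm=\max(\pm f,0)$ are subharmonic. We first show that $\{f>0\}\cap\C_+$ is connected, where $\C_+$ is the open upper half-plane.

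Let $U$ be a component of this set. Put $g=f$ on $U$ and on its mirror image, and $g=0$ elsewhere. In $\C_+$ the function $g$ is locally Lipschitz, with $|\nabla g|\le|\nabla f|$. Since $g$ is symmetric, $g\in W^{1,2}_{\rm loc}(\C)$. For a test function $\varphi\ge0$ and $\delta>0$, the subharmonicity of $f^+$ gives
\[
0\ge\int\nabla f^+\cdot\nabla\big(\varphi\min(g/\delta,1)\big)\ge\int\min(g/\delta,1)\,\nabla g\cdot\nabla\varphi .
\]
Letting $\delta\to0$ we obtain $\Delta g\ge0$. So $g$ is subharmonic after a change of its values on $\R$.

Write $\kappa=a+ib$, so that $\C_+$ corresponds to $a>0>b$. In $\mathcal S$ we have $f=q+o(1)$ at infinity, where $q=a(4a^2-12b^2-c)$. Choose $R$ so that $|f-q|<1$ on $\mathcal S\cap\{|\kappa|\ge R\}$ and $q>1$ on the convex set $\{a>R,\ -a/2<b<0\}$. This set lies in one component $U_0$.

Consider a point of $\mathcal S\cap\C_+$ with $|\kappa|\ge R$ and $f>2$. At this point $q>1$, and $q$ increases as $a$ increases with $b$ fixed. So the whole horizontal ray lies in $\{f>0\}$, and the point belongs to $U_0$. Therefore, if $U\ne U_0$, then $g$ is bounded on $\mathcal S$. By Lemma \ref{liouville}(a), $g$ is then constant. This is impossible, because $g>0$ on $U$ and $g=0$ on $U_0$. Connectedness follows.

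Now let $\mu_1<\mu_2$ lie in $\R\setminus\Sigma$, and let $c<V(\mu_2)$. Then $f$ is positive near $\mu_2$, and near some real $\mu_0<\min(\mu_1,-K)$. Join $\mu_0$ to $\mu_2$ by a simple polygonal arc through $\{f>0\}\cap\C_+$. With its mirror image it forms a Jordan curve around $\mu_1$ on which $f^-=0$. By the maximum principle $f^-(\mu_1)=0$, that is, $V(\mu_1)\ge c$. So $V$ is nonincreasing.

If $V(\mu_1)=V(\mu_2)=c$, then $f$ vanishes on a real interval in $\R\setminus\Sigma$ next to $\mu_1$. By symmetry its normal derivative vanishes there too. So $f=0$ on $\C\setminus\Sigma$, which contradicts (H1).
\end{proof}

\subsection{Backgrounds without a density of states}
A general element of $\HH$ is infinitesimally homogeneous.

\begin{lemma}\label{diff}
Let $H\in\HH$ and $T\in\R$. For almost every $X$ there is a homogeneous state $(\gamma_P,\omega_P)$, $P=(X,T)$, with the following property. For all $\la\notin\Sigma$ the function $H(\cdot;\la)$ is differentiable at $P$, with $H_X=\gamma_P$ and $H_T=-\omega_P$.
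\end{lemma}

\begin{proof}
For almost every $X$, the derivative $\pa_XH(X,T;\la)$ exists for all $\la$ in a countable dense subset of $\C\setminus\Sigma$. Take such a point as $P_0$ in \eqref{blow} and let $\delta\to0$. All limit points in the compact set $\HH$ have the same initial values, and these are linear in $X$. By Theorem \ref{unique} and Proposition \ref{homog} there is only one limit point, and it is linear in $(X,T)$.
\end{proof}

By Lemma \ref{weyl}(a),(b), for real $\la\notin\Sigma$ the function $h(\cdot,t;\la)$ has exactly one zero $y(t;\la)$, and $|y(t;\la)|\le80\Lambda^2|t|$.

\begin{proposition}\label{separate}
For any background and any $\mu_1<\mu_2$ in $\R\setminus\Sigma$,
\[
\liminf_{|t|\to\infty}\frac{y(t;\mu_1)-y(t;\mu_2)}t>0 .
\]
\end{proposition}

\begin{proof}
Let $H\in\HH$ and $H_i=H(\cdot;\mu_i)$. By Lemma \ref{weyl}(a), $H_i$ increases in $X$ at a rate bounded below. So $(X,T)\mapsto(H_1,T)$ is a bi-Lipschitz change of coordinates in the plane. By Lemma \ref{diff}, the derivative of $H_2$ in $T$ at fixed $H_1$ equals
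\[
\gamma_P(\mu_2)\big(V_P(\mu_1)-V_P(\mu_2)\big),\qquad V_P=\omega_P/\gamma_P,
\]
almost everywhere. By Theorem \ref{order} and compactness, this is at least some $c>0$. By Fubini's theorem and continuity, $H_2-cT$ is nondecreasing in $T$ along every level curve of $H_1$. Applied to the curve $H_1=0$, this shows that the zeros $Y_i(T)$ of $H_i(\cdot,T)$ satisfy $(Y_1(T)-Y_2(T))/T>0$ for $T\ne0$.

Now take a sequence $t_n\to\pm\infty$ that realizes the lower limit. Let $H$ be a limit point of \eqref{scaled} with $u_n=u$ and $\eps_n=1/|t_n|$. Along the subsequence $\eps_ny(t_n;\mu_i)\to Y_i(\pm1)$, so the lower limit is positive.
\end{proof}

\section{Scattering of solitons over a bounded background}\label{sec:scat}

\subsection{Double commutation}
Let $\phi$ be a real Weyl solution at $\mu\in\R\setminus\Sigma$. Let $a\in\{0,1\}$ and $\Omega=a+\langle\phi,\phi\rangle$. For a solution $\psi$ of \eqref{lax} at $\la\ne\mu$ put
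\begin{equation}\label{darboux}
\tilde u=u+2\pa_x^2\ln\Omega,\qquad\tilde\psi=\psi-\frac{\phi\psi_x-\phi_x\psi}{(\la-\mu)\Omega}\,\phi .
\end{equation}
By \eqref{cons}, $\Omega_t=-(8\mu+2u)\phi^2-4\phi_x^2$. Hence \eqref{darboux} is the composition of the two classical Darboux transformations generated by $\phi$ and then by $\Omega/\phi$ \cite{MS}. Consequently $\tilde u$ solves \eqref{kdv}, and $\tilde\psi$ and $\phi/\Omega$ solve \eqref{lax} for $\tilde u$, at $\la$ and at $\mu$ respectively. Differentiating \eqref{darboux} we get $\tilde\Psi=B\Psi$, where
\begin{equation}\label{B}
B(\la)=\begin{pmatrix}1&0\\ \phi^2/\Omega&1\end{pmatrix}
\left[\mathbf 1_2-\frac1{(\la-\mu)\Omega}\begin{pmatrix}-\phi\phi_x&\phi^2\\-\phi_x^2&\phi\phi_x\end{pmatrix}\right],\qquad\det B=1 .
\end{equation}

By Lemma \ref{weyl}(a), $(\phi^2+\phi_x^2)/\Omega$ is bounded. So $\tilde u$ is a background, and $B^{\pm1}$ are bounded in $(x,t)$. Hence $\psi^\pm$ are mapped to the corresponding solutions for $\tilde u$. By Shnol's theorem the two spectra agree outside $\{\mu\}$. Since $(\phi/\Omega)^2=\pa_x(1/\Omega)$, the solution $\phi/\Omega$ is square integrable at $-\infty$, and it is so at $+\infty$ exactly when $a=1$. Thus the spectrum of $\tilde u$ is $\Sigma\cup\{\mu\}$ for $a=1$, and $\Sigma$ for $a=0$.

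For Weyl solutions $\psi,\chi$ we have $\phi\psi_x-\phi_x\psi=(\la-\mu)\langle\psi,\phi\rangle$, and so
\begin{equation}\label{gauss}
\tilde\psi=\psi-\frac{\langle\psi,\phi\rangle}\Omega\phi,\qquad
\langle\tilde\psi,\tilde\chi\rangle=\langle\psi,\chi\rangle-\frac{\langle\psi,\phi\rangle\langle\phi,\chi\rangle}\Omega .
\end{equation}
The second identity holds because both sides have the same $x$-derivative and vanish at $+\infty$. In particular the case $a=0$ is the map $\B_\mu$ of \eqref{belt}.

Formula \eqref{gauss} is one step of Gaussian elimination, with pivot $\Omega$. Taking the steps with $a=0$ at the points $\la_k$, $k\in S$, therefore transforms $(u,\psi)$ into
\[
u^S=u+2\pa_x^2\ln\tau_S,\qquad\psi^S=\psi-\sum_{k,l\in S}\langle\psi,\psi_k\rangle(\Gram_S^{-1})_{kl}\,\psi_l ,
\]
where $\Gram_S=[\Gram_{kl}]_{k,l\in S}$. The order of the steps does not matter, so the maps $\B_\mu$ commute. For $j\notin S$,
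\begin{equation}\label{schur}
\tau_{S\cup\{j\}}/\tau_S=\langle\psi_j^S,\psi_j^S\rangle .
\end{equation}
This ratio decreases strictly in $x$ from $\infty$ to $0$, so the positions $x_j^\pm(t)$ are well defined.

\begin{lemma}\label{gram}
Uniformly in $(x,t)$ we have $\tau_S\asymp\prod_{k\in S}\Gram_{kk}$ and $|\pa_x\tau_S|+|\pa_x^2\tau_S|\le C\tau_S$.
\end{lemma}

\begin{proof}
By Lemma \ref{weyl}(a), $\Gram_{kl}$ and its first two $x$-derivatives are $O(\sqrt{\Gram_{kk}\Gram_{ll}})$. So it suffices to prove the lower bound for $\tau_S$. For this it suffices to bound from below the Gram determinant in $L^2(0,1)$ of the functions $\psi_k(x+\cdot,t)/|\Psi_k(x,t)|$.

Suppose that this determinant tends to $0$ along a sequence of points. Along a subsequence $u(x+\cdot,t)$ converges weak-$*$ in $L^\infty(0,1)$ to some $u_*$. The normalized functions converge in $C^1[0,1]$ to nonzero solutions of $-f''-u_*f=\la_kf$. These are linearly independent because the $\la_k$ are distinct. This is a contradiction.
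\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts {\rm[1]--[3]}]
Take the steps \eqref{darboux} with $a=1$ at $\la_1,\dots,\la_N$. The product of the pivots is $\det[\mathbf 1_N+\Gram]$, which proves [1]. By \eqref{schur}, the $j$th term of \eqref{resolution} is the case $N=1$ of this construction on the background $u^{S_j^\pm}$.

Let $y_j(t)=y(t;\la_j)$. By Lemmas \ref{gram} and \ref{weyl}(a),
\[
I_j^\pm\asymp\Gram_{jj}\asymp e^{-2h(x,t;\la_j)},\qquad\text{hence}\qquad x_j^\pm(t)=y_j(t)+O(1).
\]
So $D_j$ is bounded, and Proposition \ref{separate} gives the linear separation.

Let $t\to\pm\infty$. Given $x$, let $y_j(t)$ be the nearest to $x$ of the points $y_k(t)$, and put $S=S_j^\pm$. The other points lie at a distance at least $c|t|$ from $x$, and those to the right of $x$ are the ones with $k\in S$. So $\Gram_{kk}$ is exponentially large in $|t|$ for $k\in S$, and exponentially small for $k\notin S\cup\{j\}$. Expand $\det[\mathbf 1_N+\Gram]=\sum_{S'}\tau_{S'}$. By Lemma \ref{gram},
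\[
\det[\mathbf 1_N+\Gram]=(\tau_S+\tau_{S\cup\{j\}})(1+r),
\]
where $r,r_x,r_{xx}$ are $O(e^{-\delta|t|})$. The product $\prod_k(1+I_k^\pm)$ has the same form, because $\prod_{k\in S}I_k^\pm=\tau_S$. This proves \eqref{resolution} and completes [2].

Part [3] follows from $x_j^\pm=y_j+O(1)$, Corollary \ref{lln} and Theorem \ref{order}.
\end{proof}

\subsection{Repeated collisions}
Assume now that $u$ has a density of states. Let $\mu_1,\dots,\mu_d$ be distinct points of $\R\setminus\Sigma$, and let $\n=(n_1,\dots,n_d)$ be nonnegative integers with sum $|\n|$. For a Weyl solution $\psi$ at $\la\notin\Sigma\cup\{\mu_k\}$ put
\[
(u^\n,\psi^\n)=\prod_k\B_{\mu_k}^{n_k}(u,\psi),\qquad
g_\n(p;\la)=-\frac12\ln\frac{\int_x^\infty|\psi^\n|^2}{\int_x^\infty|\psi|^2}.
\]
By \eqref{gauss} with $\chi=\bar\psi$, we have $g_\n\ge0$. We have no bound on $u^\n$ that is uniform in $\n$, so Lemma \ref{weyl} cannot be applied uniformly to these backgrounds. The Schwarz--Pick lemma takes its place.

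\begin{theorem}\label{repeat}
For each $\mu\in\R\setminus\Sigma$, problem \eqref{green} has a unique solution, and it is positive off $\Sigma$. For each $\la\notin\Sigma\cup\{\mu_k\}$,
\[
g_\n(p;\la)=\sum_kn_k\Gr(\la,\mu_k)+o(|p|+|\n|)\qquad\text{as }|p|+|\n|\to\infty .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: a normalized transfer matrix.} Fix $p$ and $\n$, and write $g=g_\n(p;\cdot)$. Let $A(\la)$ be the product of the $|\n|$ matrices \eqref{B} at $p$, multiplied on the left by a constant matrix from $SL_2(\R)$. Put $\hat\Psi^\pm=A\Psi^\pm(p)$, with $\psi^+=\psi$.

The form $q(\Psi)=\Im(\bar\Psi_1\Psi_2)$ is invariant under $SL_2(\R)$. So, by \eqref{form}, for $\la\in\C_+$ we have
\[
q(\hat\Psi^+)=\Im\la\int_x^\infty|\psi^\n|^2,\qquad q(\hat\Psi^-)<0 .
\]
Hence $m=\hat\Psi_2^+/\hat\Psi_1^+$ maps $\C_+$ holomorphically into itself. Choose the constant matrix so that $m(i)=i$. The Schwarz--Pick lemma gives $(1+|m|^2)/\Im m\le(1+|\la|^2)/\Im\la$. Therefore
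\begin{equation}\label{pick}
2|\Im\la|\int_x^\infty|\psi^\n|^2\le|\hat\Psi^+|^2\le(1+|\la|^2)\int_x^\infty|\psi^\n|^2 .
\end{equation}
By symmetry and continuity this holds for all $\la\notin\Sigma\cup\{\mu_k\}$. For these $\la$, since $\|A^{-1}\|=\|A\|$, we get
\begin{equation}\label{upper}
g\le\ln\|A\|+O(1).
\end{equation}
For $\la\in\C_+$ we have $q(\hat\Psi^+)/|\hat\Psi^+|^2\ge\Im\la/(1+|\la|^2)$ and $q(\hat\Psi^-)<0$. So the pair $\hat\Psi^\pm$ is transversal, with a constant that depends only on $\la$. By \eqref{trans} and \eqref{pick}, for nonreal $\la$,
\begin{equation}\label{AM}
\ln\|A\,M_\la(p,p')\|=|g+h(p)-h(p')|+O(1).
\end{equation}
The errors in \eqref{upper} and \eqref{AM} are bounded independently of $p$, $p'$ and $\n$.

\emph{Step 2: the limit equation.} Take any sequence with $|p|+|\n|\to\infty$, and set
\[
s=|p|+|\n|+\max_{|\la-i|\le1/2}\ln\|A(\la)\|,\qquad Q(\la)=\prod_k(\la-\mu_k)^{n_k}.
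\]
The matrix $QA$ is a polynomial of degree at most $|\n|$. The maximum principle for $QA/(\la-i)^{|\n|}$ outside the disc gives
\[
s^{-1}\ln\|QA\|\le C+\ln^+|\la|,\qquad
0\le s^{-1}\ln\|A\|\le C+\sum_k\ln^+\frac1{|\la-\mu_k|}.
\]
Pass to a subsequence along which $p/s\to(X,T)$ and $n_k/s\to\alpha_k$. By (P1) we may also assume that $s^{-1}\ln\|QA\|$ converges, in $L^1_{\rm loc}(\C)$ and almost everywhere, to a subharmonic function $\Phi$. Put
\[
f=\Phi-\sum_k\alpha_k\ln|\la-\mu_k| .
\]
In $\C\setminus\{\mu_k\}$ this function is nonnegative and subharmonic, and it is bounded near $\infty$.

By \eqref{AM} with $p'=p$, we have $g/s\to f$ almost everywhere. Now take $p'=p+(cs,0)$ with $c\in\R$. By Corollary \ref{lln}, $(h(p')-h(p))/s\to c\gamma$. By \eqref{AM} and Lemma \ref{transfer}, $|f-c\gamma|$ is then an almost everywhere limit of locally uniformly bounded subharmonic functions in $\C\setminus\{\mu_k\}$. So it is subharmonic there, and Lemma \ref{key} gives
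\begin{equation}\label{feq}
\gamma\,\Delta f=f\,\Delta\gamma\quad\text{in }\C\setminus\{\mu_k\}.
\end{equation}

\emph{Step 3: $\Phi$ is harmonic off $\Sigma$, and $g/s\to f$ at every point outside $\Sigma\cup\{\mu_k\}$.} On a small closed disc in $\C\setminus\Sigma$, choose $\psi=\psi_\la$ holomorphic in $\la$. We claim that $\psi_\la^\n/Q(\la)$ is a holomorphic function with values in $L^2(x,\infty)$. Indeed, let $\chi_\la$ be a holomorphic family of solutions that are square integrable at $+\infty$. By \eqref{gauss} with $a=0$, its transform $\tilde\chi_\la$ is holomorphic and has no larger norm. It vanishes at $\la=\mu$, where $\chi_\mu$ is a multiple of $\phi$. So $\tilde\chi_\la/(\la-\mu)$ is such a family for $\tilde u$, and the claim follows by induction.

The logarithm of the norm of a holomorphic function is subharmonic. Hence
\[
\Phi_s=\frac1{2s}\ln\int_x^\infty|\psi^\n_\la/Q|^2+X\gamma-T\omega
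\]
is subharmonic in the disc. By Corollary \ref{lln}, $\Phi_s=-(g+\ln|Q|)/s+o(1)$, uniformly for $\la\ne\mu_k$ in the disc. Since $g\ge0$, the functions $\Phi_s$ are uniformly bounded above on any circle that avoids the $\mu_k$, and so inside it. They converge almost everywhere to $-\Phi$.

By (P1), $\Delta\Phi\le0$ in the disc, so $\Phi$ is harmonic there. Again by (P1), $\limsup\Phi_s\le-\Phi$ at every point, which says that $\liminf g/s\ge f$. The opposite inequality $\limsup g/s\le f$ follows from \eqref{upper} and (P1).

\emph{Step 4: conclusion.} Suppose that $(|p|+|\n|)/s\to0$ along a subsequence. Then all $\alpha_k=0$, so $f=\Phi$ is bounded and satisfies \eqref{feq} in all of $\C$. By Lemma \ref{liouville}(b), $f=0$. By (P1), $s^{-1}\max_{|\la-i|\le1/2}\ln\|A\|\to0$, which contradicts the definition of $s$. Hence $s=O(|p|+|\n|)$.

For $d=1$, $\mu_1=\mu$ and $p=0$ this shows that $\alpha_1>0$. Then $f/\alpha_1$ solves \eqref{green}. This solution is nonnegative, so it is positive off $\Sigma$ by the minimum principle. It is unique by Lemma \ref{liouville}(b). In the general case the same lemma gives $f=\sum_k\alpha_k\Gr(\cdot,\mu_k)$. So every sequence has a subsequence along which $g-\sum_kn_k\Gr(\la,\mu_k)=o(s)=o(|p|+|\n|)$. This proves the theorem.
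\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part {\rm[4]}]
Problem \eqref{green} is settled by Theorem \ref{repeat}, and \eqref{shift} is trivial for $N=1$. For $N\ge2$ apply Theorem \ref{repeat} with $\la=\la_j$ and the points $\la_k$, $k\ne j$. Let $x^\n(t)$ be the root of $\langle\psi_j^\n,\psi_j^\n\rangle=1$. At this point $h+g_\n=O(1)$. Since $\gamma(\la_j)>0$, Corollary \ref{lln} and Theorem \ref{repeat} give
\[
x^\n(t)=V(\la_j)t-\frac1{\gamma(\la_j)}\sum_{k\ne j}n_k\Gr(\la_j,\la_k)+r(\n,t),\qquad r=o(|t|+|\n|).
\]
Let $\mathbf e^\pm$ be the indicator vectors of $S_j^\pm$. By \eqref{schur}, the term of \eqref{mean} with index $\n$ equals $x^{\n+\mathbf e^+}(t)-x^{\n+\mathbf e^-}(t)$. This is the right side of \eqref{shift} plus $r(\n+\mathbf e^+,t)-r(\n+\mathbf e^-,t)$. In the sum over the cube these remainders cancel, except for $O(n^{N-2})$ of them. Each of those is $o(n)$, uniformly for bounded $t$.
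\end{proof}

\section{Gas of solitons for KdV}\label{sec:gas}

In this section $K=\sup_\eps\sup|u^\eps|$, increased if necessary, and $\Sigma=[-K,\infty)$.

\begin{proof}[Proof of Theorem \ref{gas}, part {\rm[1]}]
By (H4), all limit points $H$ of $\eps h_{u^\eps}(P/\eps;\la)$ have the same measures $\Delta H(X,0)$. By Theorem \ref{unique} there is only one limit point, and it is determined by these measures. So (H4) gives convergence for every $T$.

At the points $P$ of Lemma \ref{diff} put $\rho_P=\Delta\gamma_P/2\pi$. Proposition \ref{homog} gives the statements about the NDR and $v$. For $\varphi\in C_c^\infty(\C)$ consider the area integral
\[
\Theta(P)=\frac1{2\pi}\int_\C H(P;\cdot)\,\Delta\varphi .
\]
It is Lipschitz by (H2). By dominated convergence, at the points of Lemma \ref{diff},
\[
\Theta_X=\int\varphi\,d\rho_P,\qquad\Theta_T=-\int\varphi\,v_P\,d\rho_P .
\]
Integrating the first identity over $[a,b]$ identifies the limit in (H4) with $\int_a^b\rho_{X,T}\,dX$. The identity $\Theta_{XT}=\Theta_{TX}$ is \eqref{kinetic}.
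\end{proof}

\begin{proof}[Proof of Theorem \ref{gas}, part {\rm[2]}]
We first show that $\gamma_P$ and $\omega_P$ vanish at every interior point $E$ of $\Sigma_0$. Let $G=\psi^+\psi^-/W$ be the diagonal of the resolvent kernel of $u^\eps$. The function $\arg G-\pi/2$ is harmonic in $\C_+$ and bounded by $\pi/2$. Its boundary values vanish almost everywhere on $\Sigma_0$. So it extends by odd reflection across the interior of $\Sigma_0$. Hence $|\pa_\la\ln G|$ is bounded on the segment $[E,E+i]$, uniformly in $x,t,\eps$. By Lemma \ref{weyl}(a), $|G(E+i)|\asymp1$. It follows that
\[
|\Re(1/G(E+i\eta))|\le C\eta,\qquad0<\eta\le1 .
\]
For fixed nonreal $\la$ we have $\pa_x\ln|\psi^-/\psi^+|=\Re(1/G)$ and $\ln|\psi^-/\psi^+|=2h+\text{const}+O(1)$. Therefore $\gamma_P(E+i\eta)\le C\eta$, and so $\gamma_P(E)=0$. By (H2), $\omega_P(E)=0$. Finite gap solutions are reflectionless on their spectrum, so the same holds for $\gamma_0$ and $\omega_0$.

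Drop the index $P$. Let $\Gamma=[-K,\infty)\setminus\Sigma_0$, a bounded set, and extend $\Gr_0(\cdot,\mu)$ by zero to $\Sigma_0$. We claim that
\begin{equation}\label{ndr0}
\int_\Gamma\Gr_0(\la,\mu)\,d\rho(\mu)+\gamma(\la)=\gamma_0(\la),\qquad
\int_\Gamma\Gr_0(\la,\mu)\,v(\mu)\,d\rho(\mu)+\omega(\la)=\omega_0(\la).
\end{equation}
Let $\nu$ be a measure on $\Gamma$ with $0\le\nu\le C\rho$. Its potential $\int\ln|\la-\mu|\,d\nu(\mu)$ is locally bounded, because $C\gamma$ minus this potential is subharmonic and $\gamma\ge0$. The function $\Gr_0(\la,\mu)+\ln|\la-\mu|$ is subharmonic in $\la\in\C$ and harmonic off $\Sigma_0$. Moreover $\Gr_0$ lies between $0$ and the Green function of the complement of a half-line contained in $\Sigma_0$. Consequently $\int\Gr_0(\cdot,\mu)\,d\nu(\mu)$ belongs to $\D(\C)$ and tends to $0$ at infinity. It vanishes on $\Sigma_0$, and its Laplacian off $\Sigma_0$ is $-2\pi\nu$.

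Apply this to $\rho$ and to the positive and negative parts of $v\rho$, restricted to $\Gamma$. Let $f$ be the difference of the two sides of either equation in \eqref{ndr0}. Then $f\in\D(\C)$, $f\simeq0$, $f$ is harmonic off $\Sigma_0$, and $f=0$ in the interior of $\Sigma_0$. The measure $\Delta f$ has no atoms, so $f\Delta f=0$. Lemma \ref{liouville}(a) gives $f=0$, which proves \eqref{ndr0}.

By Proposition \ref{homog}, $\omega=v\gamma$ holds $\rho$-almost everywhere. Multiply the first equation of \eqref{ndr0} by $v(\la)$, subtract the second, and divide by $\gamma_0(\la)$. The result is \eqref{eos}.
\end{proof}

\begin{remark}
Where $\rho$ has a positive density $\varrho$, put $\sigma=\gamma/\varrho$. Then $\gamma=\sigma\varrho$ and $\omega=\sigma v\varrho$, so \eqref{ndr0} takes the form of the solitonic NDR in \cite[Section 5]{BJT}. Thus the spectral scaling function $\sigma$ is the Lyapunov exponent divided by the density of states. Condensates, for which $\gamma=0$ on the support of $\rho$, are not excluded anywhere in the proof.
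\end{remark}

\appendix
\section{Differences of subharmonic functions}\label{app}

Besides the maximum principle, the Riesz decomposition and the Phragm\'en--Lindel\"of and Liouville theorems \cite{Ran}, we use the following known facts.
\begin{enumerate}
\item[(P1)] \cite[Theorem 4.1.9]{Hor}. Let $v_n$ be subharmonic in a domain, locally uniformly bounded above, and not tending locally uniformly to $-\infty$. Then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $v$. Along it, $\limsup_n\sup_Ev_n\le\sup_Ev$ for every compact set $E$.
\item[(P2)] A locally bounded subharmonic function belongs to $W^{1,2}_{\rm loc}$, and its Laplacian has no atoms. It is the limit at every point of its radial mollifications.
\item[(P3)] \cite{BT}. If $v_1,v_2$ are locally bounded and subharmonic, then $\Delta\max(v_1,v_2)=\Delta v_1$ on the Borel set $\{v_1>v_2\}$.
\end{enumerate}
The space $\D(O)$ is a vector lattice. By (P2), two of its elements that agree almost everywhere are equal, and an element with $\Delta f\ge0$ is subharmonic. The first lemma is a form of Kato's inequality.

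\begin{lemma}\label{kato}
For $f\in\D(O)$ the following are equivalent: {\rm(i)} $|f|$ is subharmonic; {\rm(ii)} $f\Delta f\ge0$; {\rm(iii)} $f^+$ and $f^-$ are subharmonic.
\end{lemma}

\begin{proof}
Write locally $f=v_1-v_2$, so that $f^+=\max(v_1,v_2)-v_2$. By (P3), $\Delta|f|=\operatorname{sgn}(f)\Delta f$ on $\{f\ne0\}$. So (i) implies (ii). Again by (P3), for $\delta>0$,
\[
\Delta\max(v_1,v_2+\delta)\ge\mathbf 1_{\{f>\delta\}}\Delta v_1+\mathbf 1_{\{f\le0\}}\Delta v_2 .
\]
Letting $\delta\to0$ gives $\Delta f^+\ge\mathbf 1_{\{f>0\}}\Delta f$. The same holds for $-f$, so (ii) implies (iii). Clearly (iii) implies (i).
\end{proof}

\begin{lemma}\label{key}
Let $\gamma\ge0$ be subharmonic in $O$ and positive almost everywhere, and let $f\in\D(O)$. Then $\gamma\Delta f=f\Delta\gamma$ if and only if $|f-c\gamma|$ is subharmonic for every $c\in\R$.
\end{lemma}

\begin{proof}
Suppose that all $|f-c\gamma|$ are subharmonic. Let $a$ and $b$ be the densities of $\Delta f$ and $\Delta\gamma$ with respect to $\nu=|\Delta f|+\Delta\gamma$. By Lemma \ref{kato}, at $\nu$-almost every point $(f-c\gamma)(a-cb)\ge0$ for all rational $c$, and hence for all real $c$. The discriminant of this polynomial in $c$ is $(fb-\gamma a)^2$, and it cannot be positive. So $\gamma a=fb$.

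For the converse we adapt an energy computation from \cite{BCN}. Since $f-c\gamma$ satisfies the same equation as $f$, it suffices to show that $f\Delta f\ge0$. On $\{\gamma>0\}$ we have $f\Delta f=f^2\gamma^{-1}\Delta\gamma\ge0$. It remains to show that $f\Delta f=0$ on $Z=\{\gamma=0\}$.

Fix a real $\chi\in C_c^\infty(O)$. For $\delta>0$ put
\[
\gamma_\delta=\gamma+\delta,\qquad z=f/\gamma_\delta,\qquad\xi=\chi\gamma_\delta\nabla z,\qquad
I_\delta=-\int\chi^2\frac\delta{\gamma_\delta}f\,d\Delta f .
\]
By (P2) and mollification, we may integrate by parts against $\chi^2$ times any smooth function of $f$ and $\gamma$. The hypothesis gives $\delta\Delta f=\gamma_\delta\Delta f-f\Delta\gamma$. Testing the right side, and then the left side, against $-\chi^2z$, we obtain
\[
I_\delta=\int\xi\cdot(\xi+2f\nabla\chi),\qquad
I_\delta=\int\chi\frac\delta{\gamma_\delta}\nabla f\cdot(\xi+2f\nabla\chi).
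\]
By its definition $I_\delta$ is bounded as $\delta\to0$. So the first identity shows that $\xi$ is bounded in $L^2$. Since $Z$ has zero area, $\chi\delta\gamma_\delta^{-1}\nabla f\to0$ in $L^2$, and the second identity gives $I_\delta\to0$. On the other hand $I_\delta\to-\int_Z\chi^2f\,d\Delta f$ by dominated convergence. As $\chi$ is arbitrary, $f\Delta f=0$ on $Z$.
\end{proof}

\begin{lemma}\label{liouville}
{\rm(a)} A nonnegative subharmonic function on $\C$ that is $O(|\la|^{3/2})$ at infinity and bounded on $\mathcal S$ is constant. In particular, if $f\in\D(\C)$, $f\Delta f\ge0$ and $f\simeq0$, then $f=0$.

{\rm(b)} Let $\gamma$ be nonconstant and as in Lemma \ref{key}, with $O=\C$. If $f\in\D(\C)$ is bounded and $\gamma\Delta f=f\Delta\gamma$, then $f=0$.
\end{lemma}

\begin{proof}
(a) The complement of $\mathcal S$ is a sector of opening $\pi/2$, and $3/2<2$. By the Phragm\'en--Lindel\"of principle the function is bounded on $\C$, hence constant. For the second claim apply this to $|f|$, which is subharmonic by Lemma \ref{kato}.

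(b) By Lemmas \ref{key} and \ref{kato}, $f^\pm$ are bounded and subharmonic, so $f$ is constant. Then $f\Delta\gamma=0$. A nonconstant nonnegative function on $\C$ is not harmonic, so $\Delta\gamma\ne0$ and $f=0$.
\end{proof}

\end{document}
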